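\documentclass[review]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\tm}{\tilde\mu}

\begin{document}
\begin{frontmatter}
\title{Shock profiles of arbitrary strength for a multi-species Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Landau system for a mixture of $N\ge1$ species has a shock profile for every Mach number larger than one. The masses and concentrations are arbitrary, and the potential may be hard, soft or Coulomb. The profile is a nonnegative weak solution with finite entropy production which connects the two Maxwellians related by the Rankine--Hugoniot conditions. Earlier constructions for the Boltzmann and Landau equations are perturbative and require a Mach number close to one. Our proof uses no linearization. A degree argument in a slab fixes the position of the shock through the flux of relative entropy, and the entropy production controls the particles that move almost parallel to the shock front.
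\end{abstract}
\end{frontmatter}

\section{Introduction}

We study planar travelling waves of the Landau system for a mixture of $N\ge1$ species. The species $i$ has mass $m_i>0$ and density $f_i(t,x,v)\ge0$, and $f=(f_1,\dots,f_N)$ solves
\begin{equation}\label{eq}
\pa_tf_i+v\cdot\na_xf_i=Q_i(f),
\end{equation}
where
\begin{align*}
Q_i(f)&:=\sum_{j=1}^N\frac{c_{ij}}{m_i}\,\Div_v\int a(v-w)\Big(\frac{f_j(w)\na f_i(v)}{m_i}-\frac{f_i(v)\na f_j(w)}{m_j}\Big)dw,\\
a(z)&:=|z|^\gamma\big(|z|^2\mathbb I-z\otimes z\big),\qquad c_{ij}=c_{ji}>0 .
\end{align*}
This is the system of Gualdani and Zamponi \cite{GZ}, written in velocity variables. We allow every $\gamma\in[-3,1]$. The value $\gamma=-3$ describes Coulomb interactions.

The equilibria are vectors of Maxwellians with a common velocity and temperature. We only need those that move along $e_1$:
\begin{equation}\label{max}
M_i(v)=\rho_i\Big(\frac{m_i}{2\pi T}\Big)^{3/2}e^{-m_i|v-ue_1|^2/2T},\qquad
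\mathrm{Ma}^2:=\frac{3u^2\sum_i m_i\rho_i}{5T\sum_i\rho_i}.
\end{equation}
Let $M^-$ be such an equilibrium, with $\rho_i^->0$, $u_->0$ and Mach number $\mathrm{Ma}>1$. The Rankine--Hugoniot conditions associate with it the equilibrium $M^+$ given by
\[
\frac{u_+}{u_-}=\frac{\rho_i^-}{\rho_i^+}=\frac{\mathrm{Ma}^2+3}{4\mathrm{Ma}^2},\qquad
\frac{T_+}{T_-}=\frac{(5\mathrm{Ma}^2-1)(\mathrm{Ma}^2+3)}{16\mathrm{Ma}^2}.
\]
A \emph{shock profile} is a solution $f(x,v)$, $x\in\R$, of
\begin{equation}\label{shock}
v_1\pa_xf_i=Q_i(f),\qquad f(\pm\infty,\cdot)=M^\pm .
\end{equation}
By Galilean invariance it yields travelling waves of \eqref{eq}. Our purpose is to solve \eqref{shock} for every $\mathrm{Ma}>1$.

We first recall what is known. Near one Maxwellian, the Landau equation is governed by the coercivity of the linearized operator. We refer to Guo \cite{Guo} and Carrapatoso and Mischler \cite{CM} for one species, and to \cite{GZ} for mixtures with $\gamma\in[-2,1]$. Far from equilibrium the theory is mostly spatially homogeneous. Villani \cite{V98} built weak solutions from the entropy production, and Guillen and Silvestre \cite{GS} ruled out blow-up for one species. Junn\'e, Winter and Yolda\c{s} \cite{JWY} and Zhu \cite{Zhu} extended the monotonicity of the Fisher information to mixtures with $\gamma\ge-\sqrt8$.

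The structure of a shock is one of the oldest inhomogeneous problems in kinetic theory. Strong shocks, whose width is a few mean free paths, were computed by Mott-Smith \cite{MS} for a gas and by Tidman \cite{Tid} for a plasma, using an ansatz for $f$. Rigorous results concern weak shocks. Caflisch and Nicolaenko \cite{CN} constructed them for the Boltzmann equation, and Liu and Yu \cite{LY} proved that they are positive; see also \cite{MZ}. Albritton, Bedrossian and Novack \cite{ABN} constructed weak shocks for the mono-species Landau--Coulomb equation. All these works expand around a Maxwellian and need $\mathrm{Ma}-1$ to be small.

Profiles of arbitrary strength are known for the Navier--Stokes equations \cite{Gil}, and large profiles have been studied for discrete velocity models \cite{BIU} and for a scalar kinetic model \cite{Gol}. We are not aware of any existence result for strong shocks of the Boltzmann or Landau equation, even for one species.

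\subsection{Main results}

For a pair of species $(i,j)$ we use the coordinates
\[
z=v-w,\qquad V=\frac{m_iv+m_jw}{m_i+m_j},
\]
and the vector of rotations $\bL:=z\times\na_z$, taken at fixed $V$, as in \cite{GS,JWY,Zhu}. It is tangent to the \emph{collision spheres}, on which $V$ and $|z|$ are constant. Put $F_{ij}=f_i(v)f_j(w)$ and $\kappa_{ij}=c_{ij}(m_i+m_j)^2/(2m_i^2m_j^2)$. For test functions $\zeta=(\zeta_1,\dots,\zeta_N)$ put $Z_{ij}=\zeta_i(v)+\zeta_j(w)$. The weak form of the collision operator and the entropy production are
\begin{align}
\bk{Q(f),\zeta}&=-\sum_{i,j}\kappa_{ij}\iint|z|^\gamma\,\bL F_{ij}\cdot\bL Z_{ij}\,dvdw,\label{weakQ}\\
D(f)&=4\sum_{i,j}\kappa_{ij}\iint|z|^\gamma\,\big|\bL\sqrt{F_{ij}}\big|^2\,dvdw .\nonumber
\end{align}
If $\gamma>-2$, every $\zeta\in C_c^\infty(\R^3)^N$ is called \emph{admissible}. If $\gamma\le-2$ we also require that $\na\zeta_i(0)/m_i$ does not depend on $i$. This is no restriction when $N=1$.

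We call $f\ge0$ a \emph{weak solution} of $v_1\pa_xf=Q(f)$ if the following hold. First, $\bk v^kf\in L^1_{loc}(\R;L^1(\R^3))$ for all $k$, $\sqrt{f_i(x,\cdot)}\in H^1_{loc}$ for a.e.\ $x$, and $D(f)\in L^1(\R)$. Second,
\begin{equation}\label{weak}
-\sum_i\iint\varphi'(x)\,v_1\zeta_if_i\,dvdx=\int\varphi(x)\bk{Q(f),\zeta}\,dx
\end{equation}
for all $\varphi\in C_c^\infty(\R)$ and all admissible $\zeta$, the integrals being absolutely convergent in $(x,v,w)$.

\begin{theo}\label{thr.main}
Let $N\ge1$ and $\gamma\in[-3,1]$, and let $m_i>0$ and $c_{ij}=c_{ji}>0$ be arbitrary. For every equilibrium $M^-$ with $u_->0$ and $\mathrm{Ma}>1$ there is a weak solution $f\ge0$ of $v_1\pa_xf=Q(f)$ such that, for all $i$ and $k$,
\[
\lim_{y\to\pm\infty}\int_y^{y+1}\!\!\int\bk v^k\,|f_i(x,v)-M_i^\pm(v)|\,dvdx=0 .
\]
For a.e.\ $x$, the flux of each species and the fluxes of total momentum and energy equal those of $M^\pm$. Moreover
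\begin{equation}\label{totD}
\int_\R D(f)\,dx\le\Big(\sum_i\rho_i^-u_-\Big)\log\frac{u_+T_+^{3/2}}{u_-T_-^{3/2}} .
\end{equation}
\end{theo}

\begin{rem}
We do not prove that the profile is smooth or unique, and we give no rate of convergence at infinity. For mixtures with $\gamma\le-2$, the condition on the test functions concerns the single velocity $v=0$. The system holds in distributions on $\R\times(\R^3\setminus\{0\})$, and all conservation laws hold. What we do not show in that case is that the friction between different species is absolutely integrable near $v=0$.
\end{rem}

The proof has four steps.

In the first step we discretize $x$ by an upwind scheme in a long slab. Particles enter from the left with distribution $M^-$, and from the right with a Maxwellian that we vary. The flux $\Lambda$ of entropy relative to $M^-$ is nonpositive and decreases with $x$. As long as $\Lambda\ge-\eta$ in the middle of the slab, the conserved fluxes are close to those of $M^-$ and the total entropy production is bounded.

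The second step contains the main estimates. The conserved momentum flux bounds $\int v_1^2f$, but it does not see particles with $v_1\approx0$. We show that the entropy production prevents these particles from carrying large moments or a large density.

In the third step we use the fixed point index. If the inflow from the right is strong enough, no solution has $\Lambda\ge-\eta$ in the middle. Hence for some inflow there is a solution with $\Lambda=-\eta$ in the middle.

In the last step we pass to the limit. Only two equilibria have the limiting fluxes, and $-\eta$ separates their values of $\Lambda$. The limit must therefore connect them. Since $M^-$ is supersonic, the inequality $\Lambda\le0$ then forces the fluxes to be exactly those of $M^-$.

Several ingredients come from earlier work. A degree argument in a finite interval, with a normalization at its centre, was used for flames in \cite{BNS}. Relative entropy fluxes are a standard tool in half-space problems \cite{BGH}. Arkeryd and Nouri \cite{AN} used the entropy production to obtain compactness for the stationary Boltzmann equation in a slab. The use of $D$ to handle the singularity at $z=0$ is due to Villani \cite{V98}. Our moment estimate is of Povzner type, as in \cite{DV}, and Lemma \ref{lem.comp} is a variant of the coercivity estimates in \cite{DV,D15}.

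\subsection{Outline}
Section \ref{sec.cons} introduces the fluxes and the discrete problem, and states the uniform estimates as Theorem \ref{thr.est}. Section \ref{sec.est} proves them. Section \ref{sec.lim} contains the degree argument and the proof of Theorem \ref{thr.main}. The Appendix treats the linear problem on which the degree argument is based.

\subsection{Notation}
We write $\bk v=(1+|v|^2)^{1/2}$, $v=(v_1,v_\perp)$, $v_1^\pm=\max(\pm v_1,0)$ and $\sigma=z/|z|$. A function is \emph{axisymmetric} if it is invariant under rotations of $v$ about $e_1$. We set
\[
\bar f=\sum_if_i,\qquad F=\sum_{i,j}F_{ij},\qquad\rho=\int\bar f\,dv,\qquad\fm_k=\int|v|^k\bar f\,dv .
\]
If $Y$ depends on the pair $(i,j)$, then $\iint FY$ means $\sum_{i,j}\iint F_{ij}Y_{ij}\,dvdw$. The constants in $\lesssim$, and the constants $c,C>0$, depend on $N,m_i,c_{ij},\gamma,M^-$ and on the exponents and test functions at hand. Outside the Appendix they do not depend on the discretization.

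\section{Conserved quantities and discretization}\label{sec.cons}

Let $\tau=m_j/(m_i+m_j)$, so that $v=V+\tau z$ and $w=V+(\tau-1)z$. For a function $U$ of $v$ alone,
\begin{equation}\label{LU}
\bL U=\tau z\times\na U,\qquad\bL^2U=\tau^2(|z|^2\mathbb I-z\otimes z):\na^2U-2\tau z\cdot\na U ,
\end{equation}
where $\bL^2=\bL\cdot\bL$. For a function of $w$ one replaces $\tau$ by $\tau-1$. It follows that
\begin{equation}\label{LZ1}
|\bL Z_{ij}|\lesssim|z|\,\big|\na\zeta_i(v)/m_i-\na\zeta_j(w)/m_j\big| .
\end{equation}
If $\zeta_i=m_i\zeta_0$ for a single function $\zeta_0$, then also
\begin{equation}\label{LZ2}
|\bL Z_{ij}|+|\bL^2Z_{ij}|\lesssim|z|^2\sup_{[v,w]}|\na^2\zeta_0| .
\end{equation}

The fluxes of the collision invariants are
\[
J_i=\int v_1f_i,\qquad P=\sum_im_i\int v_1^2f_i,\qquad E=\frac12\sum_im_i\int v_1|v|^2f_i .
\]
We put $\Phi=(J_1,\dots,J_N,P,E)$, $J=\sum J_i$ and $J_*=\sum m_iJ_i$, and denote the flux of $M^-$ by $\Phi^-$. Let
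\[
H(f|M)=\sum_i\Big(f_i\log\frac{f_i}{M_i}-f_i+M_i\Big)\ge0,\qquad\Lambda(f)=\int v_1H(f|M^-)\,dv .
\]

\begin{lemma}\label{lem.eq}
There is a compact neighbourhood $\cV$ of $\Phi^-$ such that, for all small $\eta>0$ and all $\Phi\in\cV$:
\begin{itemize}
\item[(i)] $J_i>0$ and $P^2<2J_*E$;
\item[(ii)] exactly two equilibria $U^-(\Phi)$, $U^+(\Phi)$ of the form \eqref{max} have flux $\Phi$, and $U^\pm(\Phi^-)=M^\pm$;
\item[(iii)] $\Lambda(U^+(\Phi))<-\eta$, while $\Lambda(U^-(\Phi))>0$ unless $\Phi=\Phi^-$.
\end{itemize}
Moreover $-\Lambda(M^+)$ is the right-hand side of \eqref{totD}.
\end{lemma}

\begin{proof}
For the equilibrium \eqref{max},
\[
\rho_iu=J_i,\qquad JT=u(P-J_*u),\qquad E=\tfrac52Pu-2J_*u^2 .
\]
Let $u_*=5P/(8J_*)$. The condition $\mathrm{Ma}>1$ means $u>u_*$, and $T>0$ means $u<\frac85u_*$. So at $\Phi^-$ the quadratic equation for $u$ has the two simple roots $u_\mp=u_*(1\pm\xi)$, with $0<\xi<3/5$. This gives (ii). We also have $2J_*E-P^2=J_*u_-(4P-3J_*u_-)-P^2=(P-J_*u_-)(3J_*u_--P)>0$, which gives (i).

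Since $M^+$ and $M^-$ have the same flux,
\[
-\Lambda(M^+)=J\log\frac{u_+T_+^{3/2}}{u_-T_-^{3/2}}=J\big(3\,\mathrm{artanh}\tfrac{5\xi}3-5\,\mathrm{artanh}\,\xi\big),
\]
which is positive by the convexity of $\mathrm{artanh}$. The first part of (iii) follows by continuity.

For an equilibrium $U$ with parameters $(\rho_i,u,T)$, a Gaussian integration gives
\[
\Lambda(U)=u\int H(U|M^-)\,dv+\frac{(\rho T-\rho^-T_-)(u-u_-)}{T_-}.
\]
Put $\alpha=\rho/\rho^--1$, $\beta=T/T_--1$ and $\delta=u-u_-$. To second order at $M^-$, the right-hand side equals
\[
u_-\sum_i\frac{(\rho_i-\rho_i^-)^2}{2\rho_i^-}+\rho^-\Big(\frac34u_-\beta^2+\frac{5\mathrm{Ma}^2}{6u_-}\delta^2+(\alpha+\beta)\delta\Big).
\]
The first sum is at least $\rho^-u_-\alpha^2/2$. Moreover $\frac12u_-\alpha^2+\frac34u_-\beta^2+(\alpha+\beta)\delta\ge-5\delta^2/(6u_-)$. So the quadratic form is positive definite when $\mathrm{Ma}>1$, and (iii) follows.
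\end{proof}

\subsection*{The discrete problem.}

Let $\ell\ge2$ be an integer, $h=1/\ell$ and $\cN=\ell^2$. For $\lambda\in[0,1]$ let $G^\lambda$ be the equilibrium with parameters $(A^\lambda\rho_i^-,(1-2\lambda)u_-,T_-)$, where $A>1$ is chosen below. Thus $G^0=M^-$. We look for $f^n(v)$, $1-\cN\le n\le\cN$, such that
\begin{equation}\label{scheme}
\begin{cases}
v_1^+(f^n-f^{n-1})+v_1^-(f^n-f^{n+1})=hQ(f^n),\\
f^{-\cN}=M^-,\qquad f^{\cN+1}=G^\lambda .
\end{cases}
\end{equation}
By a \emph{solution} we mean that each $f_i^n$ is positive, axisymmetric, in $W^{2,p}_{loc}$ for all $p<\infty$, and decays faster than every power of $|v|$. Define
\begin{align*}
\ff^{n+1/2}&=v_1^+f^n-v_1^-f^{n+1},\\
\Lambda^{n+1/2}&=\int v_1^+H(f^n|M^-)-\int v_1^-H(f^{n+1}|M^-).
\end{align*}
The left-hand side of \eqref{scheme} is $\ff^{n+1/2}-\ff^{n-1/2}$. Hence the integrals of $\ff^{n+1/2}$ against the collision invariants do not depend on $n$. We denote them again by $\Phi=(J_i,P,E)$.

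\begin{lemma}\label{lem.flux}
Every solution of \eqref{scheme} satisfies
\begin{equation}\label{Htheorem}
\Lambda^{n+1/2}+hD(f^n)\le\Lambda^{n-1/2}\le0 .
\end{equation}
If $\eta$ is small and $A$ is large, independently of $\ell$, then every solution with $\Lambda^{1/2}\ge-\eta$ has
\[
\Phi\in\cV,\qquad h\sum_nD(f^n)\lesssim1,\qquad\lambda\ne1 .
\]
\end{lemma}

\begin{proof}
Multiply \eqref{scheme} by $\log(f_i^n/M_i^-)$, integrate and sum over $i$. (This is justified in the Appendix.) The right-hand side gives $-hD(f^n)$. By the convexity of $H$, the left-hand side is at least $\Lambda^{n+1/2}-\Lambda^{n-1/2}$. Since $\Lambda^{1/2-\cN}=-\int v_1^-H(f^{1-\cN}|M^-)\le0$, we obtain \eqref{Htheorem}.

If $\Lambda^{1/2}\ge-\eta$, then $\int v_1^-H(f^{1-\cN}|M^-)\le\eta$. For $b\ge0$ we have the Young inequality
\[
b\sum_i|f_i-M_i|\le H(f|M)+(e^b-1-b)\sum_iM_i .
\]
We use it with $b=\sqrt\eta\,\bk v^2$ and compute $\Phi$ at the first interface:
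\[
|\Phi-\Phi^-|\lesssim\sum_i\int v_1^-\bk v^2|f_i^{1-\cN}-M_i^-|\lesssim\sqrt\eta .
\]
We fix $\eta$ so small that this implies $\Phi\in\cV$.

At the last interface, with $G=G^\lambda$,
\[
\Lambda^{\cN+1/2}=\int v_1^+H(f^\cN|G)+\sum_i\int\ff_i^{\cN+1/2}\log\frac{G_i}{M_i^-}+\sum_i\int v_1(M_i^--G_i).
\]
The first term is nonnegative. The second is linear in $\Phi$, because $\log(G/M^-)$ is a collision invariant. Hence $\Lambda^{\cN+1/2}\ge-C(A)$, and \eqref{Htheorem} bounds $h\sum D(f^n)$. For $\lambda=1$ we find
\[
\Lambda^{\cN+1/2}\ge J\log A-2u_-P/T_-+(1+A)\rho^-u_- .
\]
We fix $A$ so large that this is positive on $\cV$. Then $\lambda=1$ contradicts \eqref{Htheorem}.
\end{proof}

From now on $\eta$ and $A$ are fixed. Put
\[
\gamma_+=\max(\gamma,0),\qquad\varsigma=1+\frac2{2+\gamma_+}\in[5/3,2].
\]

\begin{theo}\label{thr.est}
Let $k\ge8$. Every solution of \eqref{scheme} with $\Lambda^{1/2}\ge-\eta$ satisfies, at every node $n_0$,
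\begin{align}
\int v_1^2\bk v^k\bar f^{n_0}\,dv&\lesssim1,\label{est1}\\
h\sum_{|n-n_0|\le\ell}\rho(f^n)\,\fm_k(f^n)&\lesssim1,\label{est2}\\
\rho(f^{n_0})^\varsigma&\lesssim1+D(f^{n_0}).\label{est3}
\end{align}
\end{theo}

\section{Proof of Theorem \ref{thr.est}}\label{sec.est}

Let $\cA$ be the set of all node values $f=f^n$ of solutions with $\Lambda^{1/2}\ge-\eta$, for all $\ell$ and $\lambda$. In this section $f\in\cA$ and $D=D(f)$, unless a node is indicated. The form of $\ff^{n\pm1/2}$ shows that
\begin{equation}\label{fluxineq}
\int v_1^+f_i\ge J_i,\qquad\sum_im_i\int(v_1^\pm)^2f_i\le P,\qquad\sum_im_i\int v_1^+|v|^2f_i\ge2E .
\end{equation}
In particular $\int v_1^2\bar f\lesssim1$, and $\rho\gtrsim1$ by the Cauchy--Schwarz inequality.

An integration by parts on each collision sphere gives, for any vector field $Y(v,w)$,
\begin{equation}\label{basic}
\Big|\iint F\,\bL\cdot Y\Big|\lesssim D^{1/2}\Big(\iint F|z|^{-\gamma}|Y|^2\Big)^{1/2}.
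\end{equation}
No regularity of $Y$ across the spheres is needed. Take $Y=\chi\sigma_p\bL\sigma_p$, with $\chi\ge0$ and $p\in\{1,2,3\}$. Since $\bL^2\sigma_p=-2\sigma_p$ and $|\bL\sigma_p|^2=1-\sigma_p^2$, we get
\begin{equation}\label{uncert}
\iint F\chi\lesssim\iint F\big(\chi\sigma_p^2+|\sigma_p||\bL\chi|\big)+D^{1/2}\Big(\iint F\chi^2|z|^{-\gamma}\sigma_p^2\Big)^{1/2}.
\end{equation}
For $p=1$ this transfers information from the direction $e_1$ to all directions.

For $R\in2^{\mathbb Z}$ define
\[
\mu_R=\int_{R\le|v|<2R}\bar f,\qquad\tm_R=\int_{R/4\le|v|\le8R}\bar f,\qquad\pi_R=R^{-2}\int_{R/4\le|v|\le8R}v_1^2\bar f .
\]

\begin{lemma}\label{lem.shell}
We have $\mu_R^2\lesssim\tm_R^{3/2}\pi_R^{1/2}+(DR^{-\gamma}\tm_R\pi_R)^{1/2}$.
\end{lemma}

\begin{proof}
The part of $\mu_R$ with $|v_\perp|<R/2$ is $\lesssim\pi_R\lesssim\tm_R$, so it satisfies the bound. Let $\mu'$ be the remaining part. Choose a smooth $\chi$ with values in $[0,1]$ and $|\bL\chi|\lesssim1$, such that $\chi=1$ when $|v|,|w|\in[R,2R]$ and $|z|\ge R/2$, and such that $|v|,|w|\in[R/2,4R]$ and $|z|\ge R/4$ on its support.

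If $|v_\perp|\ge R/2$ and $v_\perp\cdot w_\perp\le0$, then $|z|\ge R/2$. By axisymmetry, therefore, $\iint F\chi\ge\mu'^2/2$. On the support of $\chi$ we have $|\sigma_1|\lesssim(|v_1|+|w_1|)/R$. The integral of $F\sigma_1^2$ there is $\lesssim\tm_R\pi_R$, and that of $F|\sigma_1|$ is $\lesssim\tm_R^{3/2}\pi_R^{1/2}$. Now apply \eqref{uncert}.
\end{proof}

\subsection*{Moments.}

For $k\ge7$ and $d\ge0$ consider the weight
\[
\varpi(r)=r^k\big(1+d\bk r^{\gamma-1}\big)^{-2},\qquad\omega=(1+d)^{-2}.
\]
Uniformly in $d$, we have $k\le r\varpi'/\varpi\le k+8$, $r^2|\varpi''|\lesssim\varpi$ and $\varpi\le r^k$. On bounded intervals, $\varpi\lesssim\omega r^k$. We write $\varpi(v)=\varpi(|v|)$ and set
\[
W=\rho\int\varpi|v|^\gamma\bar f,\qquad s=\int v_1^2\,\varpi\bk v^{-3/2}\bar f .
\]

\begin{lemma}\label{lem.povzner}
Uniformly in $d$,
\begin{equation}\label{pov1}
\bk{Q(f),(m_i\varpi)_i}\le-cW+C\big(\omega+D(1+s)\big).
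\end{equation}
If $\zeta_0\in C^2$ and $|\na^2\zeta_0|\le\varpi/|v|^2$, then
\begin{equation}\label{pov2}
\big|\bk{Q(f),(m_i\zeta_0)_i}\big|\lesssim W+\omega+D(1+s).
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\max(|v|,|w|)$. In both cases \eqref{LZ2} gives
\begin{equation}\label{LZ3}
|\bL Z|+|\bL^2Z|\lesssim|z|^2\varpi(r)/r^2 .
\end{equation}
Since $\varpi(r)r^\gamma$ is increasing, $W\le\iint F\varpi(r)r^\gamma\le2W$. Let $l_R=\log(2+R)$. We will use
\begin{equation}\label{sums}
\sum_R\varpi(R)R^\gamma\tm_R\lesssim W/\rho,\qquad\sum_Rl_R^2\,\varpi(R)\pi_R\lesssim1+s .
\end{equation}

\emph{Close pairs.} Let $t(V)=1/8$ if $|V_1|\ge|V|/2$, and $t(V)=\bk V^{-k}/8$ otherwise. The set $\mathcal E=\{|z|\le t(V)|V|\}$ is a union of collision spheres. Its contribution to \eqref{weakQ} is therefore at most
\[
CD^{1/2}\Big(\iint_{\mathcal E}F|z|^{\gamma+4}\varpi(r)^2r^{-4}\Big)^{1/2}.
\]
On $\mathcal E$ the numbers $|v|,|w|,|V|$ are comparable. Where $|V_1|\ge|V|/2$ we have $|w_1|\gtrsim r$, so this part of the integral is
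\[
\lesssim\sum_R\varpi(R)^2R^\gamma\tm_R\pi_R\lesssim W(1+s).
\]
On the other part $t^{\gamma+4}\varpi(r)\le t\varpi(r)\lesssim1$, so that part is $\lesssim W$. Thus $\mathcal E$ contributes at most $\eps W+C_\eps D(1+s)$, for any $\eps>0$. Outside $\mathcal E$ we integrate by parts on the spheres, and the integrand becomes $\kappa_{ij}|z|^\gamma F_{ij}\bL^2Z_{ij}$.

\emph{Pairs of different size.} Let $|w|\le\theta|v|$, with $\theta$ small; the case $|v|\le\theta|w|$ is symmetric. These pairs lie outside $\mathcal E$, and $|z|$ is comparable to $r$. For \eqref{pov2} they contribute $O(W)$, by \eqref{LZ3}. For \eqref{pov1} we use \eqref{LU}, whose right-hand side can be computed exactly at $w=0$:
\[
\bL^2[\varpi(v)]=-2\tau(1-\tau)\,r\varpi'(r)+O(\theta\varpi(r)),\qquad\bL^2[\varpi(w)]=O(\theta^{k-2}\varpi(r)).
\]
We fix $\theta$ so small that $|z|^\gamma\bL^2Z\le-c\,\varpi(r)r^\gamma$ on these pairs.

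\emph{Pairs of comparable size.} It remains to treat the pairs outside $\mathcal E$ with $\theta<|w|/|v|<1/\theta$. If $|z|>|V|/8$, then $|z|\gtrsim r$ and $|z|^\gamma|\bL^2Z|\lesssim\varpi(r)r^\gamma$. Otherwise $|V_1|<|V|/2$, and hence
\[
|v_\perp|,|w_\perp|\gtrsim r,\qquad|z|\gtrsim r\max(|\phi|,\bk r^{-k}),
\]
where $\phi\in[-\pi,\pi]$ is the angle between $v_\perp$ and $w_\perp$. By axisymmetry we may average over $\phi$. Since $|z|^{\gamma+2}\lesssim r^{\gamma+3}/|z|$, the average of the bound \eqref{LZ3}, multiplied by $|z|^\gamma$, is $\lesssim\varpi(r)r^\gamma\log(2+r)$. So these pairs contribute at most $C\Sigma$, where
\[
\Sigma=\sum_Rl_R\,\varpi(R)R^\gamma\mu_R^2 .
\]
The integral of $F\varpi(r)r^\gamma$ over all pairs of comparable size is also $\lesssim\Sigma$. Consequently, in \eqref{pov1}, the pairs of different size contribute at most $-cW+C\Sigma$. It suffices to prove that
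\begin{equation}\label{Sigma}
\Sigma\le\eps W+C_\eps\big(\omega+D(1+s)\big).
\end{equation}

Apply Lemma \ref{lem.shell}. By \eqref{sums} and the Cauchy--Schwarz inequality, its second term contributes $\lesssim(DW(1+s))^{1/2}$. Since $\pi_R\lesssim R^{-2}$, its first term contributes at most
\[
C\sum_R\frac{l_R}{R\sqrt\rho}\;\rho\,\varpi(R)R^\gamma\tm_R .
\]
The terms with $l_R\le\eps R\sqrt\rho$ add up to at most $C\eps W$. For the others $R$ is bounded, because $\rho\gtrsim1$, and so $R\le C_\eps\rho^{-1/2}$. They add up to at most
\[
C_\eps\,\omega\rho^{3/2}\sum_{R\le C_\eps\rho^{-1/2}}R^{k+\gamma-1}\le C_\eps\,\omega\rho^{(4-k-\gamma)/2}\le C_\eps\,\omega .
\]
This proves \eqref{Sigma} and the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{est1} and \eqref{est2}]
Fix $n_0$ and $k\ge7$. Let $\varpi^n$ be the weight with $d=|n-n_0|h/b$, where $b\ge1$ will be large. Let $\omega^n,W^n,s^n$ be the corresponding quantities for $f^n$. We have $h\sum\omega^n\lesssim b$ and
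\begin{equation}\label{window}
|\varpi^{n\pm1}-\varpi^n|\lesssim\frac hb\bk v^{\gamma-1}\varpi^n,\qquad|v_1|\bk v^{\gamma-1}\le|v|^\gamma .
\end{equation}
Set $S=\max_ns^n<\infty$ and
\[
X=h\sum_nW^n+\int v_1^-\varpi^{-\cN}\bar f^{1-\cN}+\int v_1^+\varpi^{\cN+1}\bar f^\cN .
\]
Test \eqref{scheme} with $m_i\varpi^n$ and sum by parts in $n$. The two inflow terms are bounded. The two outflow terms have the good sign, and they are the last two terms of $X$ up to the factors $m_i$. By \eqref{window} and $\rho\gtrsim1$, the differences of the weights produce at most $(C/b)h\sum W^n$. We fix $b$ so large that \eqref{pov1} absorbs this. Since $h\sum D(f^n)\lesssim1$, we obtain
\begin{equation}\label{X}
X\lesssim1+S .
\end{equation}

To bound $S$, let $R_0\ge1$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_2$, and put
\[
\zeta^n=v_1\varpi^n\bk v^{-3/2}\chi(v/R_0),\qquad\Theta^n=\sum_im_i\int\zeta^n\,\ff_i^{n+1/2}.
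\]
The integrand of $\Theta^n$ is nonnegative, since $v_1\ff^{n+1/2}=(v_1^+)^2f^n+(v_1^-)^2f^{n+1}$. Therefore
\[
s^n\lesssim\Theta^n+\Theta^{n-1}+C(R_0).
\]
At the left end, $\Theta^{-\cN}\lesssim1+R_0^{-1/2}X$. The scheme gives
\[
\Theta^n-\Theta^{n-1}=h\bk{Q(f^n),(m_i\zeta^n)_i}+\sum_im_i\int(\zeta^n-\zeta^{n-1})\,\ff_i^{n-1/2}.
\]
We have $|\na^2\zeta^n|\lesssim R_0^{-1/2}\varpi^n/|v|^2$, so \eqref{pov2} bounds the first term. By \eqref{window}, the second is $\lesssim R_0^{-1/2}h(W^n+W^{n-1})$, where $W^{-\cN}\lesssim1$ is computed from $M^-$. Summing over $n$ and using \eqref{X}, we find
\[
S\le C(R_0)+CR_0^{-1/2}(1+X+S)\le C(R_0)+CR_0^{-1/2}S .
\]
For large $R_0$ this gives $S\lesssim1$, and then $X\lesssim1$. Finally $\varpi^n\gtrsim|v|^k$ for $|n-n_0|\le\ell$. As $k\ge7$ is arbitrary, \eqref{est1} and \eqref{est2} follow.
\end{proof}

\subsection*{The density.}

A very dense state must be cold. It then cannot carry the energy flux, and the faster particles that do carry it heat it at a high rate. The next proof makes this quantitative.

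\begin{proof}[Proof of \eqref{est3}]
We may assume that $\rho$ is large and $D\le\rho^2$. By \eqref{est1}, $\pi_R\lesssim R^{-2}\bk R^{-8}$. Lemma \ref{lem.shell} then gives $(\mu_R/\rho)^4\lesssim\rho^{-1}R^{-2-\gamma_+}$. Given $\delta>0$, we can therefore choose $r=C_\delta\rho^{-1/(2+\gamma_+)}$ such that
\[
\int_{|v|\ge r}\bar f\le\delta\rho .
\]
Note that $\rho r^4\to0$ as $\rho\to\infty$.

Let $\vartheta(t)=t^4\bk t^{-8}$ and $B_0=\int\vartheta(|w|)\bar f$. By \eqref{fluxineq} and \eqref{est1},
\[
1\lesssim\Big(\int w_1^+|w|^2\bar f\Big)^2\le B_0\int w_1^2\bk w^8\bar f\lesssim B_0 .
\]
Let $U(v)=r^2U_0(v/r)$, where $U_0\in C_c^\infty(B_2)$ equals $|v|^2/2$ on $B_1$. We use \eqref{basic} with
\[
Y=\vartheta(|z|)|z|^{-2}\bL U,\qquad\bL\cdot Y=\vartheta(|z|)|z|^{-2}\bL^2U .
\]
Let $C_1$ be a large constant depending only on the masses. By \eqref{LU}:
\begin{itemize}
\item if $|z|\ge C_1r$ and $|v|\le r$, then $\bL\cdot Y\ge\tau^2\vartheta(|z|)$;
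\item if $|z|\ge C_1r$ and $r\le|v|\le2r$, then $|\bL\cdot Y|\lesssim\vartheta(|z|)$;
\item if $|z|\le C_1r$, then $|\bL\cdot Y|\lesssim r^4$.
\end{itemize}
For $|v|\le2r$, the functions $\vartheta(|z|)+r^4$ and $\vartheta(|w|)+r^4$ are comparable. Taking first $\delta$ small and then $\rho$ large, we get
\[
\iint F\,\bL\cdot Y\ge(c-C\delta)\rho B_0-C\rho^2r^4\gtrsim\rho B_0 .
\]
On the other hand $|z|^{-\gamma}|Y|^2\lesssim r^2\vartheta(|z|)1_{|v|\le2r}$, so that $\iint F|z|^{-\gamma}|Y|^2\lesssim r^2\rho B_0$. Hence \eqref{basic} gives $D\gtrsim\rho B_0/r^2\gtrsim\rho^\varsigma$.
\end{proof}

This completes the proof of Theorem \ref{thr.est}. We derive two consequences, which give compactness in $x$ and in $v$. Both use the function
\[
B(v)=\int|v-w|^2\bk{v-w}^{-8}\bar f(w)\,dw .
\]
By axisymmetry, \eqref{fluxineq} and Lemma \ref{lem.eq}(i),
\[
\sum_im_i\int w_1^+|w-v|^2f_i(w)\,dw\ge2E-2v_1^+P+|v|^2J_*\ge2E-\frac{P^2}{J_*}\gtrsim1 .
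\]
The Cauchy--Schwarz inequality and \eqref{est1} now give
\begin{equation}\label{B}
B(v)\gtrsim\bk v^{-10}.
\end{equation}

\begin{lemma}\label{lem.Gamma}
Let $\zeta$ be admissible and $\Gamma=\iint F|z|^\gamma|\bL Z|^2$. There is $\alpha<1$ such that, for every $\eps>0$,
\[
\Gamma\le\eps\rho\,\fm_8+C_\eps(1+D)^\alpha .
\]
\end{lemma}

\begin{proof}
Let $q=\gamma+2$ if $\gamma>-2$, and $q=1$ otherwise. Put $q'=\min(q,2)$ and $\psi=|z|^q\bk z^{-q-2}$. Then
\[
\bL\psi=0,\qquad\psi\sigma_1^2\lesssim|z_1|^{q'},\qquad\psi^2|z|^{-\gamma}\sigma_1^2\lesssim z_1^2 .
\]
By \eqref{uncert} and \eqref{est3},
\begin{equation}\label{psi}
\iint F\psi\lesssim\rho^{2-q'/2}+(D\rho)^{1/2}\lesssim(1+D)^{\alpha_0}
\end{equation}
for some $\alpha_0<1$. Here we used $2-q'/2<\varsigma$, which holds because $\varsigma=2$ if $\gamma\le0$ and $q'=2$ if $\gamma>0$.

By \eqref{LZ1}, $|z|^\gamma|\bL Z|^2\lesssim|z|^{\gamma+2}$. For $R\ge1$, the region $|z|\ge R$ contributes $\lesssim R^{-5}\rho\,\fm_8$ to $\Gamma$. The region $1\le|z|\le R$ is controlled by \eqref{psi}, and so is the region $|z|\le1$ if $\gamma>-2$.

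Let $\gamma\le-2$ and $|z|\le1$. Admissibility and \eqref{LZ1} give $|z|^\gamma|\bL Z|^2\lesssim(|v|^2+|w|^2)/|z|$, and $\bL Z$ vanishes unless $v$ and $w$ lie in a fixed centred ball $K$. For $v\in K$, axisymmetry gives $B(v)\gtrsim\int_K|w_\perp|^2\bar f$. Also $B(v)\gtrsim1\gtrsim\int w_1^2\bar f$. Hence $B(v)\gtrsim\int_K|w|^2\bar f$, and this region contributes at most
\[
C\sup_{w_*\in K}\int\frac{B(v)\bar f(v)}{|v-w_*|}\,dv .
\]
Let $U(v)=(\delta^2+|v-w_*|^2)^{1/2}$. It is convex, $|\na U|\le1$, and two eigenvalues of $\na^2U$ equal $1/U$. So \eqref{LU} gives $\bL^2U\ge\tau^2|z|^2/U-2|z|$. For $Y=\bk z^{-8}\bL U$ we have $|z|^{-\gamma}|Y|^2\lesssim\psi$. Using \eqref{basic} and letting $\delta\to0$, we obtain
\[
\int\frac{B(v)\bar f(v)}{|v-w_*|}\,dv\lesssim\iint F\psi+D^{1/2}\Big(\iint F\psi\Big)^{1/2}.
\]
By \eqref{psi}, the lemma holds with $\alpha=(1+\alpha_0)/2$.
\end{proof}

Let $\mathcal Y$ be the metrizable space $\big(L^2_{loc}(\R^3)\cap L^1(\bk v^4dv)\big)^N$.

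\begin{lemma}\label{lem.comp}
If $f\in\cA$ and $D+\fm_8\le K$, then
\[
\int a(v-w)\bar f(w)\,dw\ge c_K\bk v^{-3}\mathbb I,\qquad\sum_i\int\bk v^{-3}|\na\sqrt{f_i}|^2\le C_K .
\]
The closure $\cK_K$ in $\mathcal Y$ of the set of these $f$ is compact. The functionals $\int v_1^\pm H(f|M^-)$ are continuous on $\cK_K$. So are the maps $f\mapsto\sqrt{F_{ij}}\,|z|^{\gamma/2}\bL Z_{ij}\in L^2(\R^6)$, for admissible $\zeta$.
\end{lemma}

\begin{proof}
In this proof the constants depend on $K$. By \eqref{est3}, $\rho\lesssim1$, and a fixed ball contains a mass $\gtrsim1$. Apply \eqref{uncert} with $p=2$ and $\chi=|z|^2\bk z^{-8}$. The left-hand side is $\int B\bar f\gtrsim1$, by \eqref{B}. Both $\chi\sigma_2^2$ and $\chi^2|z|^{-\gamma}\sigma_2^2$ are $\lesssim\min(1,|v_\perp|^2)+\min(1,|w_\perp|^2)$. Therefore $\int\min(1,|w_\perp|^2)\bar f\gtrsim1$.

It follows that a mass $\gtrsim1$ lies in a set $\{|w_\perp|\ge c,\ |w|\le C\}$. This mass is spread uniformly on circles of radius at least $c$. So for every line in $\R^3$, half of it lies at distance $\gtrsim1$ from that line.

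Let $\tilde a(z)=|z|^2\bk z^{-5}(|z|^2\mathbb I-z\otimes z)$, which is smooth and satisfies $\tilde a\le a$. For a unit vector $\xi$, the number $|z\times\xi|$ is the distance from $w$ to the line $v+\R\xi$. Hence $\tilde a*\bar f\gtrsim\bk v^{-3}\mathbb I$, which gives the first bound.

Replace $a$ by $\tilde a$ in $D$, which decreases $D$, and expand the square. The cross terms are multiples of $\iint\tilde a(z)\na f_i(v)\cdot\na f_j(w)$. They are $O(\rho^2)$ after two integrations by parts, since the second derivatives of $\tilde a$ are bounded. Thus
\[
\sum_i\int(\tilde a*\bar f)\,\na\sqrt{f_i}\cdot\na\sqrt{f_i}\lesssim D+\rho^2,
\]
which gives the second bound.

By Sobolev's inequality $\bk v^{-3}f$ is bounded in $L^3$. Compactness follows from Rellich's theorem and the bound on $\fm_8$. The same bounds make $\bk vH(f|M^-)$ uniformly integrable and tight. Finally $|z|^\gamma|\bL Z|^2\lesssim|z|^{-1}+\bk z^3$, this function vanishes unless $v$ or $w$ lies in a fixed ball, and $|z|^{-1}\in L^2_{loc}$. The continuity statements follow.
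\end{proof}

\section{Convergence to the shock profile}\label{sec.lim}

We first find a discrete solution whose transition lies in the middle of the slab.

\begin{prop}\label{prop.pin}
For every $\ell$ there are $\lambda\in[0,1]$ and a solution of \eqref{scheme} with $\Lambda^{1/2}=-\eta$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the cone of families $g=(g_i^n)$ of nonnegative continuous axisymmetric functions for which $\|g\|=\sup\bk v^{10}|g_i^n(v)|$ is finite. We identify $M^-$ with the constant family. By Lemma \ref{lem.sup} in the Appendix and \eqref{fluxineq}, there are $K$ and $\rho_*>0$ such that all solutions with $\Lambda^{1/2}\ge-\eta$ satisfy $\|f\|<K$ and $\rho(f^n)>\rho_*$. The set
\[
\Omega=\{g\in\mathcal C:\ \|g\|<K,\ \ \rho(g^n)>\rho_*\ \text{for all }n,\ \ \Lambda^{1/2}(g)>-\eta\}
\]
is bounded and relatively open in $\mathcal C$, and it contains $M^-$.

Let $\cL[g]$ be the linear operator obtained by freezing the coefficients of $Q$ at $g$, so that $Q(f)=\cL[f]f$. Let $\mathcal Tf$ be the left-hand side of \eqref{scheme} divided by $h$. Lemma \ref{lem.lin} provides a function $\chi\ge0$ with compact support such that
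\begin{equation}\label{lin}
\chi f^n+(\mathcal Tf)^n-\cL[g^n]f^n=\chi g^n,\qquad f^{-\cN}=M^-,\quad f^{\cN+1}=G^\lambda,
\end{equation}
defines a continuous compact map $f=\Psi(\lambda,g)$, with values in $\mathcal C$. Here $g$ ranges over the convex set $\{g\in\mathcal C:\|g\|\le K,\ \rho(g^n)\ge\rho_*\}$. Its fixed points are solutions of \eqref{scheme}.

We use the fixed point index for compact maps on bounded relatively open subsets of a closed cone \cite{Amann}. It equals one for a constant map with value in the set, it vanishes when there is no fixed point, and it is invariant under compact homotopies with no fixed point on the relative boundary.

Consider the homotopy $g\mapsto\Psi(0,\theta g+(1-\theta)M^-)$, $\theta\in[0,1]$. At $\theta=0$ it is the constant map $M^-$. Its fixed points solve
\[
\mathcal Tf=\theta Q(f)+(1-\theta)\big(\cL[M^-]f-\chi(f-M^-)\big),
\]
with inflow $M^-$ at both ends. Multiply by $\log(f/M^-)$, integrate, and sum over the species and the nodes. The right-hand side is nonpositive, because $\cL_i[M^-]f_i=\Div\big(A_i[M^-]M_i^-\na(f_i/M_i^-)\big)$, with the matrix $A_i\ge0$ of the Appendix. After multiplication by $h$, the left-hand side equals
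\[
\Lambda^{\cN+1/2}-\Lambda^{1/2-\cN}+\sum_n\int\big(v_1^+H(f^{n-1}|f^n)+v_1^-H(f^{n+1}|f^n)\big).
\]
Here $\Lambda^{\cN+1/2}\ge0\ge\Lambda^{1/2-\cN}$. So the sum vanishes, and $f=M^-$. Therefore $\Psi(0,\cdot)$ has index one on $\Omega$.

By Lemma \ref{lem.flux}, $\Psi(1,\cdot)$ has no fixed point in $\overline\Omega$. Hence some $\Psi(\lambda,\cdot)$ has a fixed point on the relative boundary of $\Omega$. By the choice of $K$ and $\rho_*$, this fixed point has $\Lambda^{1/2}=-\eta$.
\end{proof}

For each $\ell$ take such a solution, and define
\[
f^{[\ell]}(x)=f^n,\qquad\Lambda^{[\ell]}(x)=\Lambda^{n+1/2}\qquad\text{for }nh\le x<(n+1)h .
\]
The function $\Lambda^{[\ell]}$ is nonincreasing and bounded uniformly in $\ell$. It satisfies
\begin{equation}\label{pin}
-\eta\le\Lambda^{[\ell]}\le0\ \text{ for }x<0,\qquad\Lambda^{[\ell]}\le-\eta\ \text{ for }x>0 .
\end{equation}
We restrict $\ell$ to a sequence along which the fluxes converge to some $\Phi\in\cV$.

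\begin{prop}\label{prop.lim}
Let $|y_\ell|\le\ell/2$. Along a subsequence, $f^{[\ell]}(\cdot+y_\ell)\to f$ in $L^1_{loc}(\R;L^1(\bk v^kdv))$ for all $k$, and $\Lambda^{[\ell]}(\cdot+y_\ell)\to\Lambda(f)$ almost everywhere. The limit is an axisymmetric weak solution with flux $\Phi$, and
\begin{equation}\label{Hlimit}
\int_{x'}^{x''}D(f)\,dx\le\Lambda(f(x'))-\Lambda(f(x''))\qquad\text{for a.e.\ }x'<x'' .
\end{equation}
\end{prop}

\begin{proof}
We omit the shifts and work on a bounded interval $I$. By Theorem \ref{thr.est}, the functions $D$, $\rho^\varsigma$ and $\rho\,\fm_k$ of $f^{[\ell]}$ are bounded in $L^1(I)$, for every $k\ge8$. This has three consequences:
\begin{itemize}
\item the set of $x\in I$ with $f^{[\ell]}(x)\notin\cK_K$ has measure $O(1/K)$;
\item each moment is uniformly integrable on $I$, because $\fm_p\lesssim\rho(\rho\,\fm_k)^{p/k}$ for $p<k$;
\item each $\Gamma$ is uniformly integrable on $I$, by Lemma \ref{lem.Gamma}.
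\end{itemize}

Let $\zeta$ be supported in $\{v_1>0\}$ or in $\{v_1<0\}$; it is then admissible. The function $x\mapsto\sum_i\int v_1\zeta_if_i^{[\ell]}(x)\,dv$ is bounded. By \eqref{scheme}, its increment between $x'$ and $x''$ is at most
\[
C\Big(\int_{x'-h}^{x''+h}D\Big)^{1/2}\Big(\int_{x'-h}^{x''+h}\Gamma\Big)^{1/2}.
\]
By the Arzel\`a--Ascoli argument, these functions converge uniformly along a subsequence, for all $\zeta$ in a countable dense family.

This family separates the points of the compact set $\cK_K$. Hence two elements of $\cK_K$ are close in $\mathcal Y$ whenever finitely many suitable integrals of this type are close. It follows that $f^{[\ell]}$ is a Cauchy sequence in measure on $I$, with values in $\mathcal Y$. Let $f$ be its limit. Uniform integrability of the moments gives convergence in $L^1(I;L^1(\bk v^kdv))$ for all $k$.

The functions $f^{[\ell]}(\cdot+h)$ have the same limit, so $f$ has flux $\Phi$. The set where $f\notin\cK_K$ has measure $O(1/K)$. In particular $\sqrt{f_i(x)}\in H^1_{loc}$ for a.e.\ $x$. By Lemma \ref{lem.comp}, $\Lambda^{[\ell]}\to\Lambda(f)$ in measure, and a.e.\ along a further subsequence.

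The functions $|z|^{\gamma/2}\bL\sqrt{F_{ij}^{[\ell]}}$ are bounded in $L^2(I\times\R^6)$. They converge weakly to $|z|^{\gamma/2}\bL\sqrt{F_{ij}}$, because $\sqrt{F_{ij}^{[\ell]}}\to\sqrt{F_{ij}}$ in $L^1(I;L^2(\R^6))$. Weak lower semicontinuity and \eqref{Htheorem} give \eqref{Hlimit}, and hence $D(f)\in L^1(\R)$.

For admissible $\zeta$, the functions $\sqrt{F_{ij}^{[\ell]}}\,|z|^{\gamma/2}\bL Z_{ij}$ converge in $L^2(\R^6)$, in measure on $I$, by Lemma \ref{lem.comp}. Since $\Gamma$ is uniformly integrable, they converge strongly in $L^2(I\times\R^6)$. The integrand in \eqref{weakQ} is twice the product of this strongly convergent sequence and the weakly convergent one above. We test \eqref{scheme} with $\varphi(nh)\zeta$, sum by parts and pass to the limit. This gives \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thr.main}]
Let $f$ be given by Proposition \ref{prop.lim} with $y_\ell=0$. The function $\Lambda(f(x))$ is essentially nonincreasing and bounded. By \eqref{pin}, its limits $\Lambda_\pm$ at $\pm\infty$ satisfy
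\[
\Lambda_+\le-\eta\le\Lambda_-\le0 .
\]

Let $y_p\to\pm\infty$. Choose $\ell_p\ge2|y_p|$ increasing so fast that, on the interval $[y_p,y_p+1]$, the differences $f^{[\ell_p]}-f$ and $\Lambda^{[\ell_p]}-\Lambda(f)$ tend to zero, in all weighted $L^1$ norms and in measure respectively. Apply Proposition \ref{prop.lim} with the shifts $y_p$. Along a subsequence, $f(\cdot+y_p)$ converges on $[0,1]$ to a function $\hat f$ with flux $\Phi$ and $\Lambda(\hat f)=\Lambda_\pm$. By \eqref{Hlimit}, $D(\hat f)=0$ a.e.\ on $[0,1]$.

Fix such a point $x$. Each $\hat f_i$ is nonzero, because $J_i>0$, and $\hat f_i(v)\hat f_i(w)$ is constant on collision spheres. A nonnegative integrable function with finite energy and this property is a Maxwellian, by a classical theorem \cite{Vrev}. The identities $\bL F_{ij}=0$ then force the velocities and temperatures to coincide. By axisymmetry $\hat f(x)$ has the form \eqref{max}, so it equals $U^-(\Phi)$ or $U^+(\Phi)$.

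Now use Lemma \ref{lem.eq}(iii). At $-\infty$ we have $\Lambda_-\ge-\eta$, so $\hat f=U^-(\Phi)$. Since $\Lambda_-\le0$, this forces $\Phi=\Phi^-$, and so $\hat f=M^-$. At $+\infty$ we have $\Lambda_+\le-\eta$, so $\hat f=U^+(\Phi^-)=M^+$. The limits do not depend on the sequence $y_p$, which proves the convergence at $\pm\infty$. Finally \eqref{Hlimit} and Lemma \ref{lem.eq} give \eqref{totD}.
\end{proof}

\section{Appendix}

Here $\ell$ is fixed and the constants may depend on it. The operator with frozen coefficients is $\cL_i[g]f_i=\Div(A_i\na f_i-b_if_i)$, where
\[
A_i=\sum_j\frac{c_{ij}}{m_i^2}\,a*g_j,\qquad b_i=-2\sum_j\frac{c_{ij}}{m_im_j}\,(|z|^\gamma z)*g_j .
\]

\begin{lemma}\label{lem.lin}
Given $K$ and $\rho_*>0$, there is a bounded continuous radial function $\chi\ge0$ with compact support which has the following properties. For $g\in\mathcal C$ with $\|g\|\le K$ and $\rho(g^n)\ge\rho_*$, problem \eqref{lin} has a unique solution $f$ in $W^{2,p}_{loc}$, $p>3$, with $\|f\|<\infty$. It is positive and axisymmetric, and it decays faster than every power. The map $(\lambda,g)\mapsto f$ is continuous and compact.
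\end{lemma}

\begin{proof}
The coefficients $A_i$, $\Div A_i$, $b_i$ and $\Div b_i$ are continuous and grow at most polynomially. The matrix $A_i$ is locally uniformly elliptic, because $\bar g$ is bounded, has mass at least $\rho_*/2$ in a fixed ball, and therefore cannot concentrate near a line. For $-3<q\le3$,
\[
\int|z|^qg_j(w)\,dw=\bk v^q\int g_j+O(\bk v^{q-1}),\qquad\int|z|^q\bk w^2g_j(w)\,dw\lesssim\bk v^q .
\]
Let $\psi_k=\bk v^{-k}$ and $\beta_i=\sum_jc_{ij}(m_im_j)^{-1}\int g_j\gtrsim\rho_*$. Using $a(z)v=a(z)w$ and $z\cdot v=|z|^2+z\cdot w$, we find
\begin{align*}
\Div(A_i\na\psi_k)&=O(\bk v^{\gamma-1})\psi_k,\\
-b_i\cdot\na\psi_k&=\big(-2k\beta_i\bk v^\gamma+O(\bk v^{\gamma-1})\big)\psi_k,\\
-\Div b_i&=2(3+\gamma)\beta_i\bk v^\gamma+O(\bk v^{\gamma-1}).
\end{align*}
For $\gamma=-3$, the term $-\Div b_i$ is a linear combination of the $g_j$, so the last line still holds. Hence, for every $k>4$,
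\begin{equation}\label{barrier}
\cL_i[g]\psi_k\le-c\bk v^\gamma\psi_k\qquad\text{outside a ball }B_{R_k}.
\end{equation}
Choose $\chi$ so large on $B_{R_9}\cup B_{R_{11}}$ that $(\chi-\cL_i[g])\psi_k>0$ everywhere, for $k=9$ and $k=11$. Since $\mathcal T$ vanishes on families independent of $n$, the functions $\psi_9$ and $\psi_{11}$ are strict supersolutions of the homogeneous system.

The coupling between the nodes is cooperative. So the maximum principle for strong solutions \cite[Chapter 9]{GT} holds on every ball, and the Dirichlet problem with zero boundary values is solvable there. The solutions lie between $0$ and $C\psi_{11}$, because $\chi g$ has compact support and the inflow data are Maxwellians. Letting the radius tend to infinity gives a solution $0\le f\le C\psi_{11}$.

Comparison with $\eps\psi_9$, $\eps\to0$, gives uniqueness, and uniqueness gives axisymmetry. Comparison with $C_k\psi_k+\eps\psi_9$ outside a large ball gives rapid decay, by \eqref{barrier}. The strong maximum principle, applied node by node starting from the inflow, gives positivity. Interior $W^{2,p}$ estimates and the bound $f\le C\psi_{11}$ give compactness in the norm $\|\cdot\|$. Continuity follows from compactness and uniqueness.
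\end{proof}

We now justify the multiplications by $\log(f/M^-)$ in Lemma \ref{lem.flux} and Proposition \ref{prop.pin}. For one component $f$ we have
\begin{align*}
\log f\,\Div(A\na f-bf)={}&\Div\big(A\na(f\log f-f)-bf\log f\big)\\
&-\frac{A\na f\cdot\na f}f+b\cdot\na f .
\end{align*}
Integrate against a cutoff on $B_R$. In the first and last terms, move all derivatives onto the cutoff and the coefficients. These terms converge as $R\to\infty$, because $f$ and $f\log f$ decay rapidly, and the first one tends to zero. The products $-f^{n\pm1}\log f^n$, which come from $\mathcal T$, are bounded below by rapidly decaying functions; the same holds for $-\chi M^-\log f^n$. By monotone convergence these terms and $A\na f\cdot\na f/f$ are integrable, and the formal identities hold. The usual symmetrization gives $\sum_i\int Q_i(f)\log f_i=-D(f)$. The polynomial weights used in Section \ref{sec.est} are handled by the same cutoff.

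\begin{lemma}\label{lem.sup}
For fixed $\ell$, the solutions of \eqref{scheme} with $\Lambda^{1/2}\ge-\eta$ satisfy $\|f\|\le C$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.flux} and Theorem \ref{thr.est}, $D(f^n)$ and all moments of $f^n$ are bounded at each node. By Lemma \ref{lem.comp}, $A_i\gtrsim\bk v^{-3}\mathbb I$ and $\bk v^{-3}f^n$ is bounded in $L^3$. Interpolation with the moments bounds $\bk v^kf^n$ in $L^2$ for every $k$. Consequently $|A_i|\lesssim\bk v^3$. By the Hardy--Littlewood--Sobolev inequality, $\|b_i\|_{L^6(B_1(v_0))}\lesssim\bk{v_0}^2$.

The scheme gives
\[
-\Div(A_i\na f_i^n-b_if_i^n)\le h^{-1}|v_1|\,(f_i^{n-1}+f_i^{n+1}).
\]
We apply the local boundedness estimate for subsolutions \cite{St}, which allows $b_i\in L^q$ with $q>3$ and a source in $L^{q/2}$. Moser's iteration shows that its constant depends polynomially on the ellipticity bounds and on the norm of $b_i$. Hence
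\[
f_i^n(v_0)\lesssim\bk{v_0}^C\sum_{|n'-n|\le1}\|f_i^{n'}\|_{L^2(B_1(v_0))},
\]
and the right-hand side decays faster than every power of $|v_0|$.
\end{proof}

\end{document}
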